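\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bQl}{{\bf Q}_{\ell}}
\newcommand{\bP}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cX}{{\cal X}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{On the standard conjectures for degenerating varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a local field of characteristic $p$. We prove Grothendieck's standard conjecture of Hodge type for all products of polarized varieties with totally degenerate reduction over $K$. For arbitrary smooth projective varieties, with no hypothesis on their models, we prove it on tensor products of those parts of the middle cohomology where all Jordan blocks of the monodromy have maximal size. As a consequence, the standard conjectures, including the equality of homological and numerical equivalence, hold for all products of varieties uniformized by Drinfeld's upper half spaces over $K$.
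\end{abstract}
\parindent=0cm
\parskip=5pt
{\bf AMS Subject Classification}: 14C25 (primary) and 14F20, 14G17, 14G20 (secondary)

\section*{Introduction}

Let $K$ be a local field of characteristic $p$, let $A$ be a polarized abelian variety over $K$, and let $f\mapsto f'$ be the Rosati involution. Weil proved that ${\rm Tr}(ff')>0$ for every nonzero endomorphism $f$. If $A$ has split toric reduction, this can be read off from the special fibre: endomorphisms act faithfully on the character lattice of the torus, and $f'$ is the adjoint of $f$ for the monodromy pairing, which is positive definite.

Weil's inequality is a special case of Grothendieck's {\it standard conjecture of Hodge type} [Gr]. For a smooth projective variety of dimension $n$ with an ample class $L$, this predicts that
$$(-1)^k\deg(z\cdot z\cdot L^{n-2k})>0$$
for every nonzero primitive algebraic class $z$ of codimension $k$ in $\ell$-adic cohomology. Here we derive this inequality from monodromy, in every codimension, on arbitrary products of sufficiently degenerate varieties.

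In characteristic zero the conjecture follows from Hodge theory. In characteristic $p$ it is classical for $k\le 1$. Ancona proved it, modulo numerical equivalence, for abelian fourfolds [An], and Ito, Ito and Koshikawa treated squares of K3 surfaces [IIK]. For abelian varieties in general it follows from Milne's theorem [Mi] and the proof of the Hodge conjecture for CM abelian varieties in the recent preprint [OA]. It is also known for some varieties whose cohomology is entirely algebraic ([It], [Har]), and it passes from a smooth special fibre to the generic fibre. Our method requires neither a lifting to characteristic zero nor a relation with abelian varieties, and it applies to motives that are not of abelian type.

The contents are as follows. In \S 2 we describe two kinds of degeneration. The first, {\it totally degenerate reduction}, is a condition on the strata of a semistable model. The second involves only the Galois representation: a subspace of $H^n(X)$, where $n=\dim X$, is called {\it Steinberg} if all Jordan blocks of the monodromy operator on it have size $n+1$. Our main results (Theorems 1 and 2 of \S 6) give the inequality above for products of totally degenerate varieties and for tensor products of Steinberg subspaces. In the first case we also show that homological equivalence does not depend on $\ell$.

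The main application (Theorem 3) is to compact quotients of Drinfeld's upper half spaces. These include the modular varieties of Laumon, Rapoport and Stuhler [LRS], which are function field analogues of Shimura varieties. We show that every product of such quotients over $K$ satisfies all the standard conjectures, the polarization being any sum of polarizations of the factors. In particular, homological and numerical equivalence agree on these products.

The linear algebra of \S 3 is due to M. Saito [SaM] and Guill\'en and Navarro Aznar [GN]. It was applied to cycles on the strata of a special fibre by Bloch, Gillet and Soul\'e [BGS], K\"unnemann [Ku2], Ito [It] and Zhang [Zh]. Raskind and Xarles [RX] put a rational structure on the graded cohomology of a totally degenerate variety; see also Andr\'e [And]. For a single totally degenerate variety, Theorem 1 is a short step from these works. To treat products, and varieties about whose strata nothing is known, we introduce in \S 4 a notion of rational class that is visibly multiplicative. It rests on Ayoub's nearby motives and Bondarko's weight structures. In \S 5 we determine the sign of the cup product on these classes by comparison with a power of a Tate curve.

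We do not prove the standard conjectures in general. The argument needs large monodromy, so it says nothing new about varieties over finite fields. Also, in Theorem 1 the polarization of each factor has to extend to an ample class on its model.

\section{Notation and Preliminaries}

Let $R$ be the valuation ring of $K$, with uniformizer $\pi$ and finite residue field $F$, and let $\ell\neq p$ be a prime. Varieties over $K$ are smooth, projective and geometrically connected. For a scheme $X$ over $K$ or $F$, we write $H^*(X)$ for the $\bQl$-cohomology over an algebraic closure. If $X$ is smooth and projective, $A^k(X)\subset H^{2k}(X)(k)$ is the $\bQ$-span of the classes of cycles over the algebraic closure, and $\la x,y\ra=\int_X x\cup y$. We omit Tate twists when they are clear.

For $L$ ample and $n=\dim X$, the standard conjectures are the following.
\begin{itemize}
\item[$A(X,L)$:] $L^{n-2k}:A^k(X)\to A^{n-k}(X)$ is bijective for $2k\le n$.
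\item[$B(X)$:] The Lefschetz operator $\Lambda$ is algebraic.
\item[$C(X)$:] The K\"unneth projectors are algebraic.
\item[$D(X)$:] Homological and numerical equivalence agree.
\item[$I(X,L)$:] $(-1)^k\la z,L^{n-2k}z\ra>0$ for all nonzero $z\in A^k(X)$, $2k\le n$, that are primitive, i.e.\ satisfy $L^{n-2k+1}z=0$.
\end{itemize}
By [Kl], $B$ is stable under products and implies $A$ and $C$. Together, $A$ and $I$ imply $D$, and $D$ implies that $A^k(X)\otimes\bQl$ injects into cohomology.

For $X$ over $K$, let $N:H^i(X)\to H^i(X)(-1)$ be the monodromy operator. It is a derivation for the cup product and is skew-adjoint. The symbol $\Gr$, applied to cohomology, refers to the filtration by Frobenius weights. A class $z\in A^k(X)$ is fixed by an open subgroup of the Galois group. Hence $Nz=0$, and $z$ has an image $\bar z\in\Gr_{2k}H^{2k}(X)(k)$ which vanishes only if $z=0$.

We call $X$ {\it semistable} if it has a projective strictly semistable model $\cX$ over $R$. We then denote by $Y$ the special fibre, and by $Y^{(a)}$ the disjoint union of the intersections of $a+1$ distinct components of $Y$. The connected components of the $Y^{(a)}$ are the {\it strata}. After an unramified extension, we always assume them to be geometrically connected.

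Products of semistable varieties are semistable, and semistability persists over finite extensions of $K$ ([Ha]; [SaT], \S 1). By [dJ], any finite set of varieties therefore admits semistable alterations over a common finite extension. It follows from the weight spectral sequence (\S 5) that the weights on $H^*(X)$ always lie in $[0,2\dim X]$.

On the cohomology of a semistable variety, inertia acts unipotently, so it fixes each algebraic class. By taking a norm, we see that such a class is represented by a $\bQ$-cycle defined over an unramified extension of $K$.

\section{Totally degenerate varieties and Steinberg subspaces}

\begin{definition}
A polarized variety $(X,L)$ over $K$ is totally degenerate if it has a projective strictly semistable model on which a positive multiple of $L$ extends to an ample line bundle, and every stratum $Z$ satisfies the following conditions:
\begin{itemize}
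\item[a)] $H^*(Z)$ is spanned by algebraic classes;
\item[b)] $I(Z,L)$ holds for the restriction of this line bundle.
\end{itemize}
\end{definition}

\begin{remark}\rm
This is a weakened form of the definition in [RX]. Condition a) implies $D(Z)$. It does not depend on $\ell$, since it says that the total Betti number of $Z$ equals the rank of its group of cycles modulo numerical equivalence. After an unramified extension, we assume that $A^*(Z)$ is spanned by cycles defined over $F$.
\end{remark}

\begin{definition}
Let $(X,L)$ be any polarized variety over $K$, of dimension $n\ge1$. A subspace $S\subset H^n(X)$ is Steinberg if it is stable under an open subgroup of the Galois group and all Jordan blocks of $N$ on $S$ have size $n+1$. We say that $X$ is of Steinberg type if $H^*(X)=\bQl[L]+S$ for such an $S$.
\end{definition}

\begin{remark}\rm
Grade $S$ by the weights of a lift of Frobenius, and choose a homogeneous Jordan basis for $N$. Since $N$ lowers weights by $2$, every Jordan block runs from weight $2n$ to weight $0$. Hence $\Gr\, S\subset\sum_s N^s\Gr_{2n}H^n(X)$. As the weight $2n+2$ does not occur in $H^*(X)$, we also have $LS=0$.
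\end{remark}

\begin{example}\rm
\begin{itemize}
\item[i)] A model whose strata are smooth projective toric varieties satisfies a) and b). After a finite extension, an abelian variety with toric reduction has such a model [Ku1].

\item[ii)] Let $\Omega^n$ be Drinfeld's upper half space over $K$ and let $\Gamma\subset PGL_{n+1}(K)$ be discrete, cocompact and torsion free. Then $X=\Gamma\backslash\Omega^n$ is a projective variety [Mu]. By Schneider and Stuhler ([SS], \S 5; see also [It], \S 6), its cohomology outside degree $n$ is spanned by powers of $L$, and the primitive part of $H^n(X)$ has dimension $(n+1)\dim\Gr_{2n}H^n(X)$. Now $N^n$ is injective on $\Gr_{2n}H^n(X)$, by Proposition 1 below applied to an alteration. So $X$ is of Steinberg type. At sufficiently small level, the geometric components of the proper modular varieties of [LRS] are of this form over the completion at infinity [BS].

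\item[iii)] Suppose that $p\nmid n+2$ and $|\psi|>1$, and consider the Dwork hypersurface $\sum x_i^{n+2}=(n+2)\psi\prod x_i$ in $\bP^{n+1}$. The part of its primitive cohomology fixed by the diagonal automorphisms is a single Jordan block of size $n+1$ [Ka], so it is Steinberg. For $n=3$ the global monodromy group is $Sp_4$, on whose Lie algebra $({\rm ad}\,N)^3\ne0$. This motive is therefore not of abelian type, because $N^2=0$ on $H^1$ of any abelian variety.
\end{itemize}
\end{example}

\section{Polarized modules}

A {\it module of dimension $n$} is a finite dimensional bigraded $\bQ$-vector space $U=\bigoplus U^{i,j}$ with pairings $U^{i,j}\times U^{2n-i,n-j}\to\bQ$ and commuting operators
$$L:U^{i,j}\to U^{i+2,j+1},\qquad N:U^{i,j}\to U^{i,j-1}.$$
We require that $\la x,y\ra=(-1)^i\la y,x\ra$, that $L$ be self-adjoint and that $N$ be skew-adjoint. We also require that $L$ and $N$ be the two raising operators of a representation of $SL_2\times SL_2$ in which $U^{i,j}$ has weight $(i-n,\,i-2j)$.

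An element $x\in U^{i,j}$ is {\it biprimitive} if $b=n-i$ and $a=2j-i$ are nonnegative and $L^{b+1}x=N^{a+1}x=0$. We call $U$ {\it polarized} if
\begin{equation}
(-1)^{i(i-1)/2}\la x,L^bN^ax\ra>0
\end{equation}
for all nonzero biprimitive $x$. For example, if $Z$ satisfies $A(Z,L)$ and $I(Z,L)$, then $A^*(Z)$ is polarized, with $A^k(Z)$ in bidegree $(2k,k)$ and $N=0$.

For $x\in U^{i,j}$ put $Q(x,y)=(-1)^{i(i-1)/2}\la x,y\ra$. Both $L$ and $N$ are skew-adjoint for $Q$, and $Q$ is invariant under $SL_2\times SL_2$. Let $w\in SL_2\times SL_2$ be the Weyl element, normalized so that for biprimitive $x$ we have
$$w\Big(\frac{L^rN^s}{r!\,s!}x\Big)=(-1)^{r+s}\frac{L^{b-r}N^{a-s}}{(b-r)!\,(a-s)!}x.$$
The form $(x,y)=Q(x,wy)$ is symmetric, and the Lefschetz decomposition is orthogonal for it. Moreover, $(L^rN^sx,L^rN^sx)$ is a positive multiple of the left side of (1). Thus $U$ is polarized if and only if $(\ ,\ )$ is positive definite.

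\begin{lemma}
The tensor product of two polarized modules is polarized, for the pairing $\la x\otimes x',y\otimes y'\ra=(-1)^{ii'}\la x,y\ra\la x',y'\ra$, where $i,i'$ are the first degrees of $x,x'$.
\end{lemma}

{\bf Proof:} Since $\binom{i+i'}2=\binom i2+\binom{i'}2+ii'$, the form $Q$ of the tensor product is $Q\otimes Q'$. The Weyl element acts by $w\otimes w$, so $(\ ,\ )$ is a tensor product of positive definite forms.

The next lemma is the result of [SaM] and [GN] mentioned above. We recall the proof, to make clear that the signs in the hypothesis do not matter.

\begin{lemma}
Let $U$ be polarized, and let $d:U^{i,j}\to U^{i+1,j}$ be a differential commuting with $L$ and $N$. Assume that $\la dx,y\ra=\pm\la x,dy\ra$, with a sign depending only on the bidegree. Then $\ker d$ contains a subrepresentation that maps isomorphically onto $\ker d/{\rm im}\,d$. In particular, the cohomology is polarized.
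\end{lemma}

{\bf Proof:} In each bidegree, $d'=w^{-1}dw$ agrees up to sign with the adjoint $d^*$ of $d$ for $(\ ,\ )$. The element $d\in{\rm End}(U)$ is a highest weight vector of weight $(1,1)$. So there is an equivariant linear map $u\mapsto d_u$ from $\bQ^2\otimes\bQ^2$ to ${\rm End}(U)$ sending a highest weight vector to $d$.

If $u\neq0$ is decomposable, then $d_u$ is conjugate to $d$, so $d_u^2=0$. Hence $d_u^2=\det(u)\,\square$ for all $u$, where $\square$ is an invariant operator. By polarizing this identity we find $\square=\pm(dd'+d'd)$. The images of $d$ and $d^*$ are orthogonal, so $\ker\square=\ker d\cap\ker d^*$. This is the required subrepresentation.

\section{Rational classes}

We use triangulated categories of motives with rational coefficients ([Ay2], [CD]), and write $h(X)=f_*\one$ for the motive of a scheme with structure map $f$. The constructible motives over $F$ carry a bounded weight structure ([Bo1], [Bo2]). Its heart consists of the Chow motives, that is, the summands of sums of objects $h(Z)(j)[2j]$ with $Z$ smooth and projective. We need the following properties.
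\begin{itemize}
\item The shift $[1]$ raises weights by one, and weights add under tensor product.
\item There are no nonzero maps from an object of weight $\le -1$ to one of weight $\ge0$.
\item If $M$ has weight $\le m$ (resp.\ $\ge m$), its $\ell$-adic realization $H^i(M)$ has Frobenius weights $\le i+m$ (resp.\ $\ge i+m$), by [De].
\item The thick subcategory generated by a set of Chow motives inherits a weight structure, whose heart consists of the summands of their finite sums.
\end{itemize}
Put $G^{i,j}_\ell(M)=\Gr_{2j}H^i(M)(j)=G_\ell^{0,0}(M(j)[i])$.

\begin{definition}
A family $(x_\ell)\in\prod_{\ell\ne p}G^{0,0}_\ell(M)$ is a rational class if there are morphisms
$$M\stackrel{u}{\longleftarrow}M_0\stackrel{v}{\longrightarrow}P\stackrel{\gamma}{\longleftarrow}\one$$
such that $P$ is a Chow motive, the fibre of $v$ has weight $\le-1$, and for each $\ell$ there is an $m_\ell\in G_\ell^{0,0}(M_0)$ with $u(m_\ell)=x_\ell$ and $v(m_\ell)=\gamma(1)$. Rational classes in bidegree $(i,j)$ are those of $M(j)[i]$.
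\end{definition}

\begin{lemma}
\begin{itemize}
\item[(i)] Rational classes form a $\bQ$-vector space, and they are preserved by morphisms of motives and by tensor products.
\item[(ii)] If $M$ is a Chow motive, its rational classes of bidegree $(0,0)$ are the classes of the elements of $\Hom(\one,M)$. In particular, those of $\one$ are the rational numbers, embedded diagonally.
\end{itemize}
\end{lemma}

{\bf Proof:} For (i), take direct sums of diagrams, compose $u$ with a morphism, or take tensor products of diagrams. In the last case, note that $M_0'$ has weight $\le0$. The fibre of $v\otimes v'$ is an extension of ${\rm fib}(v)\otimes M_0'$ and $P\otimes{\rm fib}(v')$, so it has weight $\le-1$.

For (ii), the composite ${\rm fib}(v)\to M_0\to M$ vanishes for weight reasons. So $u=u'v$ for some $u':P\to M$, and $x_\ell$ is the class of $u'\gamma$. For the converse take $M_0=P=\one$.

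Call a Chow motive $P$ {\it split} if the map $\Hom(\one,P)\to H^0(P)$ has a kernel independent of $\ell$, and has a $\bQ$-form of $H^0(P)$ as its image for every $\ell$. This property passes to sums and summands.

\begin{lemma}
If $M$ lies in the thick subcategory generated by the split Chow motives, then $G^{0,0}_\ell(M)$ is spanned by rational classes.
\end{lemma}

{\bf Proof:} In this subcategory choose weight decompositions
$$M_0\to M\to M',\qquad M_1\to M_0\to P,\qquad M_2\to M_1\to P'[-1],$$
where $M'$ has weight $\ge1$, $M_r$ has weight $\le-r$, and $P,P'$ are split Chow motives. The functors $G^{i,0}_\ell$ take triangles to long exact sequences. By weights, $G_\ell^{0,0}(M')$, $G_\ell^{0,0}(M_1)$ and $G_\ell^{1,0}(M_2)$ vanish. Hence $G_\ell^{0,0}(M_0)$ surjects onto $G_\ell^{0,0}(M)$, and
\begin{equation}
G_\ell^{0,0}(M_0)=\ker\big(H^0(P)\to H^0(P')\big).
\end{equation}
The last map comes from a morphism of split Chow motives. So its kernel is spanned by classes of elements $\gamma\in\Hom(\one,P)$ that lie in the kernel for all $\ell$ at once. Each such $\gamma$ defines a rational class of $M$.

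\medskip
We now recall Ayoub's unipotent nearby motive. Let $i$ and $j$ be the inclusions of the closed and generic points of ${\rm Spec}\,R$. Let $\one\to{\cal K}\to\one(-1)$ be the Kummer motive of $\pi$. For a motive $M$ over $K$, one sets
$$\Upsilon(M)={\rm hocolim}_m\ i^*j_*(M\otimes{\rm Sym}^m{\cal K}).$$
This functor is triangulated and lax symmetric monoidal, it commutes with twists, and $\Upsilon(\one)=\one$. It carries a natural operator $N:\Upsilon\to\Upsilon(-1)$. For $X$ semistable of dimension $n$, the object $\Upsilon h(X)$ is the full nearby motive, and we use the following results ([Ay1], Chapter 3; [Ay2], \S\S 10--11).
\begin{itemize}
\item[(N1)] $\Upsilon h(X)$ is constructible, and its realization is $H^*(X)$ with the action of a lift of Frobenius. The operator $N$ realizes, up to sign, to the monodromy operator. The identification is compatible with correspondences and with exterior products.
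\item[(N2)] There is a morphism $h(Y)\to\Upsilon h(X)$ realizing to the specialization map. It is an isomorphism if $\cX$ is smooth.
\item[(N3)] Poincar\'e duality induces $(\Upsilon h(X))^\vee\cong\Upsilon h(X)(n)[2n]$.
\end{itemize}
Write $G^{i,j}_\ell(X)=\Gr_{2j}H^i(X)(j)$, and let $V^{i,j}(X)$ be the space of rational classes of $\Upsilon h(X)$ in bidegree $(i,j)$. By Lemma 3, $V(X)=\bigoplus V^{i,j}(X)$ is stable under $N$ and exterior products, and it contains the classes of cycles defined over $K$. Moreover, the Poincar\'e pairing of two rational classes is a rational number independent of $\ell$.

\begin{lemma}
Let $X$ be semistable of dimension $n$. The map $V^{i,j}(X)\otimes\bQl\to G^{i,j}_\ell(X)$ is bijective for $(i,j)=(n,0)$ and $(n,n)$. If $X$ is totally degenerate, it is bijective for all $(i,j)$.
\end{lemma}

{\bf Proof:} By proper base change, localization, the Mayer--Vietoris sequences and absolute purity, $i^*j_*h(X)$ lies in the thick subcategory $\cal T$ generated by the $h(Z)(-r)[-2r]$, with $Z$ a stratum and $r\ge0$. Since ${\rm Sym}^m{\cal K}$ is an iterated extension of $\one,\dots,\one(-m)$, every term of the colimit defining $\Upsilon h(X)$ lies in $\cal T$. Being constructible, hence compact, $\Upsilon h(X)$ is a summand of one of these terms. So it lies in $\cal T$.

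The generators of $\cal T$ and their duals are split, since their $H^0$ is zero, $H^0(Z)$ or $H^{2\dim Z}(Z)$. Lemma 4 now gives surjectivity for $(n,0)$ and, by (N3), for $(n,n)$. In the totally degenerate case $h(Z)(r)[2r]$ is split for every integer $r$, so we get surjectivity for all $(i,j)$.

For injectivity, suppose that $\sum\lambda_kx_k$ maps to zero, with $x_k\in V^{i,j}(X)$ and $\lambda_k\in\bQl$ not all zero. The equations $\sum\lambda_k\la x_k,y\ra=0$, for $y\in V^{2n-i,n-j}(X)$, have rational coefficients. So they have a nonzero rational solution $(\mu_k)$. The classes $y$ span the dual space for every prime, and therefore $\sum\mu_kx_k=0$.

\begin{lemma}
Let $\gamma$ be a $\bQ$-cycle of codimension $k$ on $Y^{(a)}$ whose class is, for every $\ell$, a cocycle of the Mayer--Vietoris complex $H^{2k}(Y^{(\bullet)})$. Then its image in $G_\ell^{2k+a,k}(X)$ under specialization is rational.
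\end{lemma}

{\bf Proof:} The closed covering of $Y$ by its components gives a finite decreasing filtration $\sigma^\bullet$ of $h(Y)$ with graded pieces $h(Y^{(a)})[-a]$. Take $M_0=\sigma^a(k)[2k+a]$ and $P=h(Y^{(a)})(k)[2k]$. As in (2), the class of $\gamma$ lifts to $G^{0,0}_\ell(M_0)$. Now apply (N2).

\section{The pairing on the weight spectral sequence}

Fix $\ell$, and let $X$ be semistable of dimension $n$. Let $\Psi$ be the complex of nearby cycles on the geometric special fibre. Then $\Psi[n]$ is a perverse sheaf, with a monodromy filtration. We recall its description from [RZ], \S 2 and [SaT], \S 2. The associated graded object is the sum of the complexes
$$\Psi_{Z,s}=\bQ_{\ell,Z}(s-a)[-a],\qquad Z\subset Y^{(a)}\ \mbox{a stratum},\quad 0\le s\le a,$$
where $\Psi_{Z,s}$ occurs in filtration degree $a-2s$. It has the following properties.
\begin{itemize}
\item[(S1)] $N$ maps $\Psi_{Z,s}$ to $\Psi_{Z,s+1}(-1)$ by plus or minus the identity if $s<a$, and it kills $\Psi_{Z,a}$.
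\item[(S2)] The spectral sequence with $E_1=\bigoplus H^*(\Psi_{Z,s})$ has $E_2=\Gr\,H^*(X)$. Up to signs, $d_1$ is the sum of the alternating restriction maps and of their transposes, the alternating Gysin maps.
\item[(S3)] Up to signs, the terms with $s=a$ form the Mayer--Vietoris complex of $Y$, and their inclusion induces the specialization map.
\end{itemize}
For $x\in H^{2k}(Z)(k)$, let $[x]\in E_1$ be the corresponding class of $\Psi_{Z,0}$. It has bidegree $(i,j)=(2k+a,k+a)$.

The cup product and the trace identify $\Psi(n)[2n]$ with the Verdier dual of $\Psi$, compatibly with Poincar\'e duality on $X$ ([Il], \S 4). Since $N$ is skew-adjoint, the monodromy filtration is self-dual. We obtain a pairing on $E_1$ for which $d_1$ is self-adjoint up to sign, and which induces the Poincar\'e pairing on $E_2$.

\begin{lemma}
There are constants $c_{n,a}\in\bQl$, the same for all models over $R$ of relative dimension $n$, such that
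$$\la N^s[x],N^{a-s}[y]\ra=(-1)^s\,c_{n,a}\int_Zx\cup y$$
for classes $x,y$ of even degree on a stratum $Z\subset Y^{(a)}$. All other pairs of summands of $E_1$ are orthogonal.
\end{lemma}

{\bf Proof:} The perverse sheaf $\Psi_{Z,s}[n]$ is simple with support $Z$, and only opposite filtration degrees are paired. So $\Psi_{Z,s}$ pairs only with $\Psi_{Z,a-s}$, and it does so by a scalar multiple of the trace pairing of $Z$. As $N$ is skew-adjoint, it is enough to consider $s=0$. The scalar can be computed on an \'etale neighbourhood of a general point of $Z$. There $\cX$ is \'etale over $R[t_0,\dots,t_n]/(t_0\cdots t_a-\pi)$, with the branches in their given order. All the constructions above commute with \'etale localization.

\begin{proposition}
The map $N^n:G_\ell^{n,n}(X)\to G_\ell^{n,0}(X)$ is bijective. The space $V^{n,n}(X)$ consists of the cocycles $\sum_{q}x_q[1_q]$ with all $x_q\in\bQ$, where $q$ runs over the points of $Y^{(n)}$.
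\end{proposition}

{\bf Proof:} Let $\Delta$ be the dual complex of $Y$. By (S2), $G_\ell^{n,0}(X)=H^n(\Delta,\bQl)$. Similarly, $G_\ell^{n,n}(X)$ is the kernel of the Gysin map $H^0(Y^{(n)})\to H^2(Y^{(n-1)})(1)$, which is the space $Z_n(\Delta,\bQl)$ of $n$-cycles. By (S1), $N^n$ is, up to sign, the map that regards a cycle as a cochain. Over $\bQ$, the cycles are the orthogonal complement of the coboundaries for the Euclidean inner product. So $Z_n(\Delta,\bQ)\to H^n(\Delta,\bQ)$ is bijective.

By Lemma 6 and (S3), $V^{n,0}(X)$ contains $H^n(\Delta,\bQ)$, and by Lemma 5 they are equal. Since $N$ preserves rational classes, we get $V^{n,n}(X)\subset Z_n(\Delta,\bQ)$. Lemma 5 again gives equality.

\medskip
Let $E$ be the Tate curve with period $\pi^3$, which is semistable, and let $e$ be a generator of $V^{1,1}(E)$. Then $\la e,Ne\ra$ is a nonzero rational number. We fix the sign convention for $N$, on all varieties over $K$, so that $\la e,Ne\ra>0$.

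\begin{proposition}
The number $(-1)^{a(a-1)/2}c_{n,a}$ is rational and positive.
\end{proposition}

{\bf Proof:} Choose a projective strictly semistable model $\cal E$ of $E^a$. The class $x=e\otimes\cdots\otimes e\in G_\ell^{a,a}(E^a)$ is rational and nonzero. By Proposition 1, $x=\sum x_q[1_q]$ with rational coefficients $x_q$, not all zero.

Pull $x$ back to $E^a\times\bP^{n-a}$, with the model ${\cal E}\times\bP^{n-a}$, and let $\xi$ be the hyperplane class. We compute $\la x,\xi^{n-a}N^ax\ra$ in two ways. By Lemma 7 it equals $c_{n,a}\sum x_q^2$. On the other hand $N^ax=a!\,Ne\otimes\cdots\otimes Ne$, so by the K\"unneth formula it equals $(-1)^{a(a-1)/2}\,a!\,\la e,Ne\ra^a$.

\begin{corollary}
Let $X$ be semistable of dimension $n\ge1$, and let $L$ be a divisor class over $K$ with $\deg L^n>0$. Then
$$U(X,L)=\bQ[L]\oplus\bigoplus_{s=0}^nN^sV^{n,n}(X)$$
is a polarized module consisting of rational classes.
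\end{corollary}

{\bf Proof:} The first summand is polarized because $\deg L^n>0$. For weight reasons, $L$ and $N^{n+1}$ kill $V^{n,n}(X)$, while $N^n$ is injective on it. So the second summand is a module whose biprimitive part is $V^{n,n}(X)$. For $x=\sum x_q[1_q]$ in this space we have $\la x,N^nx\ra=c_{n,n}\sum x_q^2$, so (1) follows from Propositions 1 and 2.

Finally, $L^k$ and $N^sx$ have complementary bidegrees only if $k=s=n/2$. In that case they are orthogonal, because $s\geq 1$ and $N(L^k)=0$.

\begin{corollary}
If $(X,L)$ is totally degenerate, then $V(X)$ is a polarized module and is a $\bQ$-form of $\Gr\,H^*(X)$.
\end{corollary}

{\bf Proof:} Let $C\subset E_1$ be the $\bQ$-span of the $N^s[x]$, where $x$ runs over the algebraic classes on the strata. By condition a) and (S2), $C$ is a $\bQ$-form of $E_1$, stable under $d_1$, $L$ and $N$. It is the Chow complex of [BGS] and [RX], taken modulo numerical equivalence. In particular, only even weights occur in $H^*(X)$, so $V(X)$ is a $\bQ$-form of $\Gr\,H^*(X)$ by Lemma 5.

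By Lemma 7, Proposition 2 and the hard Lefschetz theorem for the strata [De], $C$ is a module of dimension $n$. Its biprimitive elements are the $[x]$ with $x\in A^k(Y^{(a)})$ primitive. For such an element $i=2k+a$, and the left side of (1) is
$$(-1)^{a(a-1)/2}c_{n,a}\cdot(-1)^k\int_{Y^{(a)}}x^2L^{n-a-2k}.$$
For $x\ne0$ this is positive, by Proposition 2 and condition b). By Lemma 2, the cohomology $T$ of $C$ is polarized. It is also a $\bQ$-form of $\Gr\,H^*(X)$, so it remains to prove that $T\subset V(X)$.

If $t\in T$ and $Nt=0$, then by Lemma 2, $t$ is represented by a cocycle of $C$ that is killed by $N$. This cocycle lies in the terms with $s=a$, so $t$ is rational by (S3) and Lemma 6.

Next let $t\in T^{i,j}$, with $a=2j-i\ge0$ and $N^{a+1}t=0$. Then $N^at$ is rational. The map $N^a:G_\ell^{i,j}(X)\to G_\ell^{i,j-a}(X)$ is bijective, because $T$ is a module. It sends the $\bQ$-form $V^{i,j}(X)$ into the $\bQ$-form $V^{i,j-a}(X)$, hence onto it. So $t$ is rational. These elements generate $T$ under $N$, which completes the proof.

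\section{The standard conjectures}

We can allow one additional factor with good reduction. Call a polarized variety $(W,L_W)$ {\it admissible} if it has a smooth projective model over $R$ on which $L_W$ is ample, and whose special fibre $W_0$ satisfies $A(W_0,L_W)$ and $I(W_0,L_W)$. A point is admissible.

In what follows, $W$ is admissible and $X=X_1\times\cdots\times X_r$. We put $n=\dim(W\times X)$ and $L=L_W+L_1+\cdots+L_r$, where $L_i$ is a divisor class on $X_i$.

\begin{proposition}
Assume that the $X_i$ are semistable. Let $U_i\subset V(X_i)$ be polarized modules for $L_i$, $N$ and the Poincar\'e pairing, and put $U=U_1\otimes\cdots\otimes U_r$. Let $z\in A^k(W\times X)$ be the class of a $\bQ$-cycle defined over $K$, and assume that $\bar z\in H^*(W_0)\otimes_{\bQ}U$. Then $\bar z\in A^*(W_0)\otimes U$. If moreover $z\ne0$, $2k\le n$ and $L^{n-2k+1}z=0$, then
$$(-1)^k\la z,L^{n-2k}z\ra>0.$$
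\end{proposition}

{\bf Proof:} The pairings on $U$ and on $A^*(W_0)$ are rational and nondegenerate. So these spaces still inject into the graded cohomology after tensoring with $\bQl$.

Let $m=\dim X$. The cycle defines a morphism $h(X)\to h(W)(k-m)[2k-2m]$. Applying $\Upsilon$ and (N2), we obtain
$$\Upsilon h(X_1)\otimes\cdots\otimes\Upsilon h(X_r)\longrightarrow h(W_0)(k-m)[2k-2m].$$
On graded cohomology, this morphism is contraction with $\bar z$. Since $H^*(W_0)$ is pure, the contraction of $\bar z$ with $u\in U^{i,j}$ vanishes unless $i=2j$. In that case it is a rational class of bidegree $(0,0)$ of a Chow motive $h(W_0)(t)[2t]$, by Lemma 3(i). By Lemma 3(ii) it lies in $A^*(W_0)$. Using dual bases of $U$, we conclude that $\bar z\in A^*(W_0)\otimes U$.

This module is polarized by Lemma 1. Under the further hypotheses, $\bar z$ is a nonzero biprimitive element of bidegree $(2k,k)$, because $Nz=0$. So (1) gives $(-1)^k\la\bar z,L^{n-2k}\bar z\ra>0$. This number equals $(-1)^k\la z,L^{n-2k}z\ra$.

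\begin{theorem}
Let $(X_1,L_1),\dots,(X_r,L_r)$ be totally degenerate over $K$.
\begin{itemize}
\item[(i)] The conjecture $I(W\times X,L)$ holds. In particular, $I(X,L_1+\cdots+L_r)$ holds for every $\ell\ne p$.
\item[(ii)] Homological equivalence on $X$ is independent of $\ell\ne p$, and $A^k(X)\otimes\bQl\to H^{2k}(X)(k)$ is injective.
\item[(iii)] If every $X_i$ satisfies $B$, then $X$ satisfies $A$, $B$, $C$ and $D$.
\end{itemize}
\end{theorem}

{\bf Proof:} Assertions (i) and (ii) concern finitely many classes at a time. By \S 1, we may assume after an unramified extension that they come from cycles over $K$. By Corollary 2, Proposition 3 applies to every such class, with $U_i=V(X_i)$. This proves (i).

Now take $W$ to be a point. Since $\bar z$ lies in the $\bQ$-form $U$ of $\Gr\,H^*(X)$, we get the injectivity in (ii). A cycle is homologically trivial for $\ell$ if and only if $\la\bar z,u\ra=0$ for all $u\in U$. By Lemma 3, these numbers are rational and independent of $\ell$. This proves (ii). Assertion (iii) follows from (i) and the implications recalled in \S 1.

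\begin{theorem}
Let $(X_i,L_i)$ be arbitrary polarized varieties over $K$ of positive dimension. Let $S_i$ be a Steinberg subspace of the middle cohomology of $X_i$, and put $H_i=\bQl[L_i]+S_i$. Then every nonzero primitive class $z\in A^k(W\times X)$ that lies in $H^*(W)\otimes H_1\otimes\cdots\otimes H_r$ satisfies
$$(-1)^k\la z,L^{n-2k}z\ra>0.$$
In particular, no nonzero algebraic class in $S_1\otimes\cdots\otimes S_r$ is numerically trivial.
\end{theorem}

{\bf Proof:} The hypotheses persist over finite extensions of $K$. So we may assume that $z$ comes from a cycle over $K$, and that there are alterations $f_i:X_i'\to X_i$ with $X_i'$ semistable. Let $f$ be the product of the $f_i$ and the identity of $W$. The map $f^*$ is injective and Galois equivariant, and it multiplies intersection numbers by $\deg f>0$.

By Remark 2 and Lemma 5, $\Gr(f_i^*H_i)$ is contained in $U(X_i',f_i^*L_i)\otimes\bQl$. By Corollary 1, we may therefore apply Proposition 3 to $f^*z$, and this gives the inequality. For the last assertion, take $W$ to be a point and note that $L$ kills $S_1\otimes\cdots\otimes S_r$.

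\medskip
For varieties of Steinberg type this accounts for the whole cohomology, and we arrive at the following statement.

\begin{theorem}
Let $X_1,\dots,X_r$ be varieties of Steinberg type over $K$, for instance compact quotients of Drinfeld upper half spaces of any dimensions. Then, for every $\ell\ne p$, their product $X$ satisfies $A$, $B$, $C$ and $D$. It satisfies $I(X,L)$ whenever $L$ is a sum of ample classes on the factors. If at most one factor is a curve, every ample class is of this form.
\end{theorem}

{\bf Proof:} The subspace $S_i$ is primitive and orthogonal to the powers of $L_i$. Hence the operator $\Lambda$ of $X_i$ is a rational combination of the correspondences $L_i^a\times L_i^b$. So $B$ holds for each $X_i$, and therefore for $X$. Theorem 2 gives $I(X,\sum\lambda_iL_i)$ for all positive rational $\lambda_i$. The conjectures $A$, $C$ and $D$ follow as in \S 1.

By Remark 2, the kernel of $N$ on $S_i$ has weight $0$. So every divisor class on $X_i$ is a multiple of $L_i$, even when $X_i$ is a surface. Finally, $H^1(X_i)=0$ unless $X_i$ is a curve, and the last assertion follows from the K\"unneth formula.

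\begin{remark}\rm
\begin{itemize}
\item[(i)] By Theorem 3 and Jannsen's theorem [Ja], the varieties of Steinberg type over $K$ generate a semisimple abelian category of homological motives. This category does not depend on $\ell$.
\item[(ii)] Abelian varieties satisfy $B$ by Lieberman's theorem (see [Kl]). Given the conjecture of Hodge type for them ([Mi], [OA]), every polarized abelian variety $W$ with good reduction is admissible. The standard conjectures then hold for $(W\times X,L)$, with $X$ as in Theorem 3. None of the proofs above depends on [OA].
\end{itemize}
\end{remark}

\bigskip
\centerline{\bf References}

\begin{itemize}
\item[{\bf [An]}] G. Ancona, Standard conjectures for abelian fourfolds, Invent. Math. 223 (2021).
\item[{\bf [And]}] Y. Andr\'e, $p$-adic Betti lattices, in {\it $p$-adic Analysis}, Lecture Notes in Math. 1454, 1990.
\item[{\bf [Ay1]}] J. Ayoub, Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique II, Ast\'erisque 315 (2007).
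\item[{\bf [Ay2]}] J. Ayoub, La r\'ealisation \'etale et les op\'erations de Grothendieck, Ann. Sci. \'Ec. Norm. Sup. 47 (2014).
\item[{\bf [BGS]}] S. Bloch, H. Gillet and C. Soul\'e, Algebraic cycles on degenerate fibers, in {\it Arithmetic Geometry} (Cortona 1994), Cambridge Univ. Press, 1997.
\item[{\bf [Bo1]}] M. Bondarko, Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes, J. K-Theory 6 (2010).
\item[{\bf [Bo2]}] M. Bondarko, Weights for relative motives: relation with mixed complexes of sheaves, Int. Math. Res. Not. (2014).
\item[{\bf [BS]}] A. Blum and U. Stuhler, Drinfeld modules and elliptic sheaves, in Lecture Notes in Math. 1649, 1997.
\item[{\bf [CD]}] D.-C. Cisinski and F. D\'eglise, {\it Triangulated Categories of Mixed Motives}, Springer, 2019.
\item[{\bf [De]}] P. Deligne, La conjecture de Weil II, Publ. Math. I.H.E.S. 52 (1980).
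\item[{\bf [dJ]}] A.J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. I.H.E.S. 83 (1996).
\item[{\bf [GN]}] F. Guill\'en and V. Navarro Aznar, Sur le th\'eor\`eme local des cycles invariants, Duke Math. J. 61 (1990).
\item[{\bf [Gr]}] A. Grothendieck, Standard conjectures on algebraic cycles, in {\it Algebraic Geometry} (Bombay 1968), Oxford Univ. Press, 1969.
\item[{\bf [Ha]}] U. Hartl, Semi-stability and base change, Arch. Math. 77 (2001).
\item[{\bf [Har]}] S. Harashita, An explicit form of the standard conjecture of Hodge type for Hermitian varieties, with $p$-adic applications, arXiv:2610.01731.
\item[{\bf [IIK]}] K. Ito, T. Ito and T. Koshikawa, The Hodge standard conjecture for self-products of K3 surfaces, J. Algebraic Geom. 34 (2025).
\item[{\bf [Il]}] L. Illusie, Autour du th\'eor\`eme de monodromie locale, Ast\'erisque 223 (1994).
\item[{\bf [It]}] T. Ito, Weight-monodromy conjecture for $p$-adically uniformized varieties, Invent. Math. 159 (2005).
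\item[{\bf [Ja]}] U. Jannsen, Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107 (1992).
\item[{\bf [Ka]}] N. Katz, Another look at the Dwork family, in {\it Algebra, Arithmetic, and Geometry II}, Progr. Math. 270, 2009.
\item[{\bf [Kl]}] S. Kleiman, Algebraic cycles and the Weil conjectures, in {\it Dix expos\'es sur la cohomologie des sch\'emas}, North-Holland, 1968.
\item[{\bf [Ku1]}] K. K\"unnemann, Projective regular models for abelian varieties, semistable reduction, and the height pairing, Duke Math. J. 95 (1998).
\item[{\bf [Ku2]}] K. K\"unnemann, The K\"ahler identity for bigraded Hodge--Lefschetz modules and its application in non-Archimedean Arakelov geometry, J. Algebraic Geom. 7 (1998).
\item[{\bf [LRS]}] G. Laumon, M. Rapoport and U. Stuhler, $\cal D$-elliptic sheaves and the Langlands correspondence, Invent. Math. 113 (1993).
\item[{\bf [Mi]}] J.S. Milne, Polarizations and Grothendieck's standard conjectures, Ann. of Math. 155 (2002).
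\item[{\bf [Mu]}] G.A. Mustafin, Nonarchimedean uniformization, Math. USSR Sbornik 34 (1978).
\item[{\bf [OA]}] OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, September 2026.
\item[{\bf [RX]}] W. Raskind and X. Xarles, On the \'etale cohomology of algebraic varieties with totally degenerate reduction over $p$-adic fields, J. Math. Sci. Univ. Tokyo 14 (2007).
\item[{\bf [RZ]}] M. Rapoport and Th. Zink, \"Uber die lokale Zetafunktion von Shimuravariet\"aten, Invent. Math. 68 (1982).
\item[{\bf [SaM]}] M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).
\item[{\bf [SaT]}] T. Saito, Weight spectral sequences and independence of $\ell$, J. Inst. Math. Jussieu 2 (2003).
\item[{\bf [SS]}] P. Schneider and U. Stuhler, The cohomology of $p$-adic symmetric spaces, Invent. Math. 105 (1991).
\item[{\bf [Zh]}] S.-W. Zhang, Standard conjectures and height pairings, arXiv:2009.07089.
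\end{itemize}

\end{document}
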